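\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bC}{\mathbf C}
\newcommand{\Per}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Singular minimizers in hyperbolic manifolds]{Singular area minimizers and isoperimetric regions in closed hyperbolic manifolds}
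\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed arithmetic hyperbolic $8$-manifold has a finite cover with a codimension one homology class whose unique area minimizer is singular, and a finite cover whose isoperimetric regions of half volume are singular. All the singularities are modelled on the Simons cone. Thus the regularity theory for both problems is sharp for closed manifolds of constant curvature. Taking products, we obtain closed locally symmetric examples in every dimension $n+1\ge 8$, with singular sets of the maximal dimension $n-7$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed oriented Riemannian manifold of dimension $n+1$. Two basic variational problems produce hypersurfaces in $M$: one may minimize area in a class of $H_n(M;\Z)$, or minimize the perimeter $\Per(\Omega)$ among sets of prescribed volume $|\Omega|$. In both cases the solutions are smooth outside a closed set of dimension at most $n-7$, which is finite when $n+1=8$ (see \cite{Maggi,SimonBook}).

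The Simons cone shows that singularities occur locally \cite{BDG}. It is much harder to make them occur in a closed manifold, where there is no boundary to prescribe. N.~Smale \cite{Smale99,Smale00} did this for homological minimizers, and Niu \cite{Niu} for isoperimetric regions. Marshall-Stevens and Niu \cite{MN1,MN2} have since obtained many more topological types, tangent cones and singular sets, as well as nonzero mean curvature. In all these works the hypersurface is chosen first, and a $C^\infty$ metric is then built around it with cutoff functions. Niu asked whether the metric can be real analytic \cite[Remark 1.2]{Niu}.

Behind this is the question of whether singular minimizers occur for metrics that were not designed to contain them. There is reason to doubt it. For a generic metric, homological minimizers are smooth up to dimension $11$ \cite{HS,Smale93,CMS,CMSW}, and isoperimetric regions of a given volume are smooth in dimension $8$ \cite{MNP}. One might therefore expect no singular homological minimizers in a countable family of rigid spaces, such as the closed hyperbolic $8$-manifolds. We show that they occur in every arithmetic commensurability class.

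\begin{Theorem}[Singular area minimizers in hyperbolic $8$-manifolds]\label{thm:main}
Every closed arithmetic hyperbolic $8$-manifold has a finite oriented cover $M$ with a class in $H_7(M;\Z)$ whose mass minimizing integral cycle $\Sigma$ is unique and singular. The cycle $\Sigma$ is a connected hypersurface of multiplicity one. It is smooth outside a nonempty finite set, and its tangent cones at the points of this set are Simons cones.
\end{Theorem}

\begin{Theorem}[Singular isoperimetric regions in hyperbolic $8$-manifolds]\label{thm:iso}
For $M$ and $\Sigma$ as in Theorem~\ref{thm:main}, there is a finite cyclic cover of $M$ in which the isoperimetric region of half volume is unique up to deck transformations and is bounded by two isometric copies of $\Sigma$.
\end{Theorem}

\begin{Remark}\hfill
\begin{itemize}
\item The dimension is the lowest possible. In Theorem~\ref{thm:main} the sign of the curvature is also forced, since homological minimizers in closed manifolds with $\mathrm{Ric}\ge0$ are totally geodesic.
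\item Isoperimetric regions in $\HH^8$ itself are balls, so the singularities are caused by the fundamental group alone.
\end{itemize}
\end{Remark}

In higher dimensions our examples are products rather than hyperbolic manifolds.

\begin{Theorem}[Higher dimensional examples]\label{thm:product}
Let $N$ be a closed connected oriented Riemannian manifold of dimension $n-7$. Then $\Sigma\times N$ is the unique minimizer in its homology class in $M\times N$, and two copies of it bound each half volume isoperimetric region in some finite cyclic cover. In particular, both problems have solutions with $(n-7)$-dimensional singular set in closed locally symmetric spaces of every dimension $n+1\ge8$. These spaces can be taken to be Einstein if $n+1\ne9$.
\end{Theorem}

\subsection*{Idea of the construction}
By Mostow rigidity there is no parameter with which to tune a small neck into a singular point. We use symmetry instead. The Simons cone has an involution $\sigma$ which exchanges its two sides. For reasons of degree, any nearby boundary whose sides are exchanged by $\sigma$ is singular. So we need a closed minimizer which somewhere resembles the cone, lies in a symmetric homology class, and is \emph{unique}. Uniqueness is the main difficulty. A failure of it anywhere on the hypersurface, however far from the vertex, could break the symmetry and remove the singularity.

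The building blocks are the closed totally geodesic hypersurfaces of arithmetic manifolds. We choose finitely many rational half-spaces so that the set of points lying in a majority of them approximates, at infinity, one side of the cone. We then translate them by a deep subgroup of the lattice. This closes up the hypersurface, but it also introduces many other local pictures, over whose shape we have no control. In Section~\ref{sec:tight} we introduce an open uniqueness property for the asymptotic Plateau problem, called tightness. It holds for the Simons cone, and also for the unwanted pictures when the half-spaces are generic. In Section~\ref{sec:construct} we arrange the half-spaces and the group so that only tight pictures appear. In Section~\ref{sec:main} this gives a singular minimizer in a convex cocompact manifold, which we transplant to a closed one. In Section~\ref{sec:iso}, long cyclic covers play the role of the long tubes of \cite{CES,Niu}.

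\section{Preliminaries}

We write $\HH=\HH^8$, $\Sp$ for its sphere at infinity, and $B_r(x)$ for metric balls. The centre of the Poincar\'e ball is $o$, and $\Sp$ carries the round metric of this model. A \emph{cap} is an open round ball $\Delta\subset\Sp$, and $\hat\Delta\subset\HH$ is the open half-space that it bounds.

\subsection*{Perimeter minimizers}
A \emph{minimizer} in $\HH$ or $\R^8$ is a set which minimizes perimeter under compactly supported changes. We use the open representative whose boundary is the support of the perimeter measure. We recall the following facts.

\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item Minimizers are compact in $L^1_{loc}$, also under blow-up. Their perimeter measures and boundaries converge, and the convergence is smooth near regular points of the limit. Singular points are isolated, and minimizing cones in $\R^8$ are smooth away from the vertex \cite{SimonBook}. Let $\theta_E(y,r)$ be $\Per(E;B_r(y))$ divided by the area of a totally geodesic $7$-disc of radius $r$. This ratio is nondecreasing in $r$ \cite{SimonBook,Anderson}. No component of $\p E$ is compact.
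\item If $E\subset E'$ are minimizers and $x\in\p E\cap\p E'$, then the components of $\p E$ and $\p E'$ through $x$ coincide \cite{SimonMP}.
\item If a minimizer in $\R^8$ is properly contained in a singular minimizing cone, or properly contains one, then its boundary is smooth \cite[Theorem 2.1]{HS}.
\end{enumerate}

\subsection*{The Simons cone}
We use coordinates $(a,b)\in\R^4\times\R^4$ in which the Simons cone is
\[
\bC=\p W,\qquad W=\{\ip ab>0\},\qquad\text{and we put}\quad \sigma(a,b)=(-a,b).
\]
Let $\Theta>1$ be its density. Its link is connected, and $|A|^2=6r^{-2}$. A \emph{Simons point} is a singular point at which all tangent cones are rotations of $\bC$.

\begin{enumerate}[label=(P\arabic*),leftmargin=*,start=4]
\item The complement of $S_0:=\bC$ is foliated by smooth connected minimal hypersurfaces $S_t$, $t\neq0$. Those on one side of $\bC$ are dilations of each other, and $\ip x\nu$ does not vanish on them. Near infinity $S_t$ is the normal graph over $\bC$ of $(t+o(1))r^{-2}$, and $|\ip x\nu|=(3|t|+o(1))r^{-2}$ \cite{BDG,HS}.
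\item A minimizing boundary in $\R^8$ having $\bC$ as a tangent cone at infinity is a translate of some $S_t$, $t\in\R$. Every minimizing cone close enough to $\bC$ is a rotation of $\bC$ \cite{SS}; see also \cite{ES}.
\end{enumerate}

\subsection*{Arithmetic groups}
Fix a closed arithmetic hyperbolic $8$-manifold $M_0$. Since $8$ is even, $\pi_1M_0$ is commensurable, after conjugation, with a group $G=O^+(q,\cO_K)$ \cite[Chapter 6]{Morris}. Here $K$ is a totally real number field, and $q$ is an anisotropic diagonal form over $\cO_K$ of signature $(8,1)$ whose other Galois conjugates are definite. The sign $+$ means that the sheet $\HH$ of the hyperboloid is preserved. We align the axes of the ball model with those of $q$, so that $\sigma\in G$. Let $G(m)$ be the principal congruence subgroup of level $m\in\mathbb N$.

A spacelike vector $v$ defines the half-space $\{q(\cdot,v)>0\}$. This half-space and its cap are \emph{rational} if $v\in\cO_K^9$. Rational caps are dense, and the hemisphere $\Delta_0=\{a_1>0\}$ is rational. A subset of a group is \emph{separable} if it is closed in the profinite topology. We use two theorems.

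\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item $G$ has a finite index subgroup $\Gamma$ such that every convex cocompact subgroup of $\Gamma$ is a retract of a finite index subgroup of $\Gamma$. In particular, convex cocompact subgroups of $G$ are separable \cite{BHW}.
\item In a hyperbolic group whose quasiconvex subgroups are separable, the product of two quasiconvex subgroups is separable \cite{Minasyan}.
\end{enumerate}
For subgroups of $G$, quasiconvex means convex cocompact. After shrinking $\Gamma$, we assume that it is torsion free, preserves orientation and lies in $\pi_1M_0$.

A subset of $\HH$ is \emph{$c$-quasiconvex} if every geodesic segment with endpoints in it stays within distance $c$ of it. A finite union of convex sets is quasiconvex. The following is a form of Gromov's local-to-global principle.

\begin{Lemma}\label{lem:qc}
For each $c>0$ there are $R_0,c'$ with the following property. Let $R\ge R_0$, and let $Y\subset\HH$ be a closed set which coincides in each ball of radius $R$ with some $c$-quasiconvex set. Call the intersection of $Y$ with a component of its open $(c+1)$-neighbourhood a \emph{piece} of $Y$. Then each piece is $c'$-quasiconvex, and each ball of radius $R/2$ meets at most one piece.
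\end{Lemma}

\begin{proof}
The segment between two points of $Y$ in a ball of radius $R/2$ stays within $c$ of $Y$. This gives the last assertion. It also shows that two points of the neighbourhood at distance $d\le R/4$ are joined in it by a path of length at most $d+4(c+1)$. So a path in the neighbourhood whose length is within $1$ of the least possible is an $R/4$-local $(1,4c+5)$-quasigeodesic. If $R_0$ is large, it lies at bounded Hausdorff distance from the segment joining its endpoints \cite[Chapter 3]{CDP}.
\end{proof}

\section{Uniqueness for the asymptotic Plateau problem}\label{sec:tight}

\subsection{Tight boundary data}
A \emph{datum} is a pair $D=(U^+,U^-)$ of disjoint open subsets of $\Sp$. Let $\cM(D)$ be the set of minimizers $E\subset\HH$ such that, for all caps $\Delta$,
\[
\overline\Delta\subset U^+\ \Longrightarrow\ \hat\Delta\subset E,\qquad
\overline\Delta\subset U^-\ \Longrightarrow\ \hat\Delta\cap E=\emptyset .
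\]
We write $D_k\to D$ if every compact subset of $U^\pm$ lies in $U_k^\pm$ for large $k$. In that case every limit of sets $E_k\in\cM(D_k)$ belongs to $\cM(D)$.

\begin{Lemma}[cf.\ \cite{Anderson}]\label{lem:compare}
$\cM(D)$ is nonempty. If $E_i\in\cM(D_i)$ for $i=1,2$ and $U_1^-\cup U_2^+=\Sp$, then $E_1\subset E_2$.
\end{Lemma}

\begin{proof}
We begin with the comparison. The set $E_1\setminus E_2$ is bounded. In large balls we have $\Per(E_1\cap E_2)+\Per(E_1\cup E_2)\le\Per(E_1)+\Per(E_2)$, so $E_1\cap E_2$ is a minimizer. It agrees with $E_1$ outside a compact set. By (P1) and (P2) it equals $E_1$.

For existence, let $F$ be the union of the $\hat\Delta$ with $\overline\Delta\subset U^+$. Its complement is convex. Minimize perimeter among sets equal to $F$ outside $B_r(o)$. The argument just given shows that the solution contains or avoids each of the required half-spaces. Now let $r\to\infty$.
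\end{proof}

\begin{Definition}\label{def:tight}
A datum $D$ is \emph{bad at} $x\in\HH$ if one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item there are $E\subsetneq E'$ in $\cM(D)$ with
\[
|(E'\setminus E)\cap B_1(x)|\ge\tfrac12\sup_{y\in\HH}|(E'\setminus E)\cap B_1(y)|;
\]
\item $x$ is a singular point of some $E\in\cM(D)$ and is not a Simons point.
\end{enumerate}
It is \emph{tight} if there do not exist $x\in\HH$ and $D_k\to D$ with every $D_k$ bad at $x$.
\end{Definition}

If $D$ is tight, then nested elements of $\cM(D)$ coincide, and all singular points of elements of $\cM(D)$ are Simons points. Tightness is preserved by isometries and by exchanging $U^+$ with $U^-$. We call $D$ \emph{trivial} if $U^+$ or $U^-$ omits at most one point. Then $\cM(D)$ is $\{\HH\}$ or $\{\emptyset\}$, and $D$ is tight by (P1).

\begin{Lemma}\label{lem:criterion}
Suppose that, for all sequences of isometries $g_k$, every subsequence of $g_kD_k$ has a further subsequence converging to a tight datum. Then $D_k$ is tight for large $k$.
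\end{Lemma}

\begin{proof}
Otherwise, along a subsequence, there are $g_k$ such that each $g_kD_k$ is a limit of data which are bad at $o$, and $g_kD_k\to D$ with $D$ tight. Exhaust $U^\pm$ by compact sets and take a diagonal sequence. This exhibits $D$ as a limit of data which are bad at $o$.
\end{proof}

If $g_k$ leaves every compact set, then along a subsequence $g_k^{-1}o\to\zeta\in\Sp$. Up to a convergent sequence of isometries, $g_k$ is then given in a stereographic chart by $z\mapsto(z-z_k)/h_k$, with $z_k\to\zeta$ and $h_k\to0$. We say that $g_k$ \emph{zooms in at} $\zeta$.

\subsection{Generic families of caps}
Let $\cB$ be a finite family of caps and $j\in\Z$. The \emph{sheet} $D(\cB,j)$ is the datum
\begin{align*}
U^+&=\{z: z\in\Delta\text{ for at least $j$ caps }\Delta\in\cB\},\\
U^-&=\{z: z\in\overline\Delta\text{ for fewer than $j$ caps }\Delta\in\cB\}.
\end{align*}
The family is \emph{transverse} if the boundary spheres through any given point have linearly independent normals there. This condition is open and dense. A \emph{corner} is an isometric image of a family of hemispheres with linearly independent poles.

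\begin{Remark}\label{rem:zoom}
Let $\cB_k\to\cB$ with $\cB$ transverse, and let $g_k$ zoom in at $\zeta$. Along a subsequence, the spheres which do not escape from the chart converge to affine hyperplanes with independent normals, and these have a common point. So each half-space of $g_k\cB_k$ converges to $\emptyset$, to $\HH$ or to a half-space, and the limits of the last kind form a corner. The data $g_kD(\cB_k,j)$ converge to a sheet of this corner or to a trivial datum.
\end{Remark}

\begin{Lemma}\label{lem:monotone}
Let $\cB_t$ be a continuous family, and let $c>0$. Suppose that for $t<t'$ each cap of $\cB_{t'}$ contains the $c(t'-t)$-neighbourhood of the corresponding cap of $\cB_t$. Put $D_t=D(\cB_t,j)$. Then for almost every $t$:
\begin{enumerate}
\item $\cM(D_t)$ has one element $E_t$, and $\p E_t$ is smooth;
\item $\p E_t$ has a Jacobi field $\xi$ such that $\xi\ge|\ip J\nu|$ for all Killing fields $J$ in a neighbourhood of $0$.
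\end{enumerate}
\end{Lemma}

\begin{proof}
Let $t<t'$, $E\in\cM(D_t)$ and $E'\in\cM(D_{t'})$. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:slide}
gE\subset E'\quad\text{if $g$ moves each point of $\Sp$ by less than $c(t'-t)$.}
\end{equation}
In particular $E\subset E'$ and $\p E\cap\p E'=\emptyset$. The symmetric differences of pairs of minimizers are therefore disjoint for different $t$. So uniqueness fails for at most countably many $t$.

For smoothness we follow \cite{HS,Smale93}. Suppose that $E_t$ has a singular point $x_t$ for uncountably many $t$. Then there is a strictly monotone sequence $t_k\to t$ with $x_{t_k}\to x_t$. Rescale about $x_t$ by the distance $d(x_t,x_{t_k})>0$. In the limit we get a singular cone and a minimizer on one side of it which is singular at a unit vector. This contradicts (P1) and (P3).

Finally, for almost every $t$ the monotone functions $t\mapsto|E_t\cap B_l(o)|$, $l\in\mathbb N$, are all differentiable. Suppose that (1) also holds at $t$. As $h\downarrow0$, $\p E_{t+h}$ is the graph of a function $w_h>0$ over larger and larger compact parts of $\p E_t$, and $w_h/h$ is bounded in $L^1_{loc}$. By the Harnack inequality and Schauder estimates, a subsequence converges to a Jacobi field $\xi$. Applying \eqref{eq:slide} to the flows of $\pm J$ gives (2).
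\end{proof}

\begin{Proposition}\label{prop:generic}
All sheets of a corner are tight. Among the families with a given number of caps, there is an open dense set of transverse families $\cB$ such that all sheets of all subfamilies of $\cB$ are tight. This set may be taken invariant under isometries.
\end{Proposition}

\begin{proof}
Consider hemispheres $\{\ip z{e_i}>0\}$ with independent poles, and choose $e$ with $\ip e{e_i}<0$ for all $i$. The conformal field $e-\ip ezz$ points strictly out of each hemisphere. Its flow gives a family as in Lemma~\ref{lem:monotone} whose members are all isometric. So (1) and (2) hold for every sheet of every corner.

Now let $D$ be a sheet of a transverse family for which (1) and (2) hold, and let $\cM(D)=\{E\}$. We claim that $D$ is tight. By Remark~\ref{rem:zoom} and the previous paragraph, all pointed limits of $\p E$ at infinity are smooth. Hence $\p E$ has bounded curvature.

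We show that the positive function $\xi$ tends to $\infty$ at infinity. Otherwise it is bounded at points $y_k\in\p E$ which converge to the origin of an upper half-space model. By the Harnack inequality it is bounded on the intrinsic unit balls about the $y_k$. On these balls the lengths of the horizontal translation fields tend to $\infty$, so (2) forces $\nu$ to become vertical. After recentring, the balls converge smoothly to an open subset of a horosphere. This is impossible, because horospheres are not minimal.

Suppose that $D_k\to D$ and each $D_k$ is bad at $x$. Smooth convergence excludes (b) for large $k$. So there are $E_k\subsetneq E_k'$ as in (a), both converging to $E$. Let $m_k$ be the supremum in (a), and let $w_k\ge0$ be the difference of their graph functions over compact parts of $\p E$. A subsequence of $w_k/m_k$ converges to a Jacobi field $w\ge0$. Its integral over every unit ball is at most $1$, and its integral over $B_2(x)$ is at least $1/2$. Thus $w$ is bounded and nonzero, and $w/\xi$ attains a positive maximum. By the strong maximum principle $w/\xi$ is constant on that component of $\p E$. The component is noncompact, which is a contradiction. This proves the claim.

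In particular, sheets of corners are tight. Given a transverse family, increase all its radii by $t$. For almost every small $t$, Lemma~\ref{lem:monotone} and the claim apply to all sheets of all subfamilies. This proves density. Openness follows from Lemma~\ref{lem:criterion} and Remark~\ref{rem:zoom}.
\end{proof}

\subsection{The Simons datum}
We now regard $W$ and $\bC$ as subsets of the Poincar\'e ball. Let $D_\bC=(\{\ip ab>0\},\{\ip ab<0\})$. The growth estimate in Step 3 below is of the kind used in \cite{LW,MN2}.

\begin{Proposition}\label{prop:simons}
$\cM(D_\bC)=\{W\}$, and $D_\bC$ is tight.
\end{Proposition}

\begin{proof}
\textbf{Step 1. Uniqueness.} Orient $S_t$, $t\ne0$, by the normal pointing away from $\bC$, so that $\ip x\nu>0$. The conformal factor of the ball model increases with $|x|$. Hence $S_t$ has positive hyperbolic mean curvature $\operatorname{div}\nu$. Let $E\in\cM(D_\bC)$, and move the leaves outside $\overline W$ in from infinity. They meet $\Sp$ only in $U^-$, so a first contact with the closure of $E$ would be at a point of $\HH$. This violates the maximum principle. So $E\subset W$, and the same argument for the complement gives $E=W$.

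\smallskip
\textbf{Step 2. Structure near the vertex.} Let $E_k\subset E_k'$ be minimizers converging to $W$, possibly equal. Measure the distance between subsets of $\R^8$ in $L^1(B_1)$, and let $\cW$ be the set of rotations of $W$. By (P5) there is $\e>0$ such that every minimizing cone within $3\e$ of $\cW$ lies in $\cW$. By compactness there is $\eta\in(0,\Theta-1)$ such that every minimizer $F\subset\R^8$ with
\begin{equation}\label{eq:pinch}
\Theta-\eta\le\theta_F(0,r)\le\Theta\qquad\text{for all }r>0
\end{equation}
is within $\e$ of a minimizing cone. No such $F$ has distance exactly $2\e$ from $\cW$. Put
\[
\rho_k=\inf\{r>0:\ \min(\theta_{E_k},\theta_{E_k'})(y,r)\ge\Theta-\eta\ \text{ for some }y\in\overline{B_1(o)}\}.
\]
Then $\rho_k\to0$. By compactness and monotonicity there is a point $y_k$ at which both ratios are at least $\Theta-\eta$ for all $r>\rho_k$. Necessarily $y_k\to o$.

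A \emph{neck limit} is a subsequential limit of $E_k$ or $E_k'$, rescaled about $y_k$ by radii $r_k\to0$ with $\rho_k/r_k\to0$. Neck limits satisfy \eqref{eq:pinch}. If $r_k\to0$ slowly, the limit is $W$. By continuity in the radius, all neck limits are within $2\e$ of $\cW$. The tangent cones of a neck limit at $0$ and at infinity are again neck limits, so they lie in $\cW$. As they have equal density, \emph{every neck limit lies in $\cW$}.

Pass to a subsequence. If $\rho_k=0$, it follows that for large $k$ the only singular point of $E_k$ in $B_1(o)$ is $y_k$, and that it is a Simons point. If $\rho_k>0$, rescale about $y_k$ by $\rho_k$ to get limits $F\subset F'$. Their tangent cones at infinity lie in $\cW$, and they coincide because they are nested. By (P5), after a rotation, $\p F$ and $\p F'$ are translates of $S_t$ and $S_{t'}$. The two translation vectors agree, since $\ip e\nu$ changes sign on $\bC$ for $e\ne0$. Also $(t,t')\ne(0,0)$. Otherwise both density ratios at radius $\rho_k/2$ about the common vertex would tend to $\Theta$, contrary to the definition of $\rho_k$.

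When $E_k=E_k'$, this shows that if $\rho_k>0$ then $\p E_k$ is smooth in $B_1(o)$ for large $k$. So alternative (b) of Definition~\ref{def:tight} cannot hold along a sequence $D_k\to D_\bC$.

\smallskip
\textbf{Step 3. Growth of the difference.} Suppose that (a) holds at $x$ for pairs $E_k\subsetneq E_k'$, with supremum $m_k$. For large $k$, only one component of $\p E_k$, and one of $\p E_k'$, meets a given ball about $o$. These components are disjoint by (P2) and (a). Hence $\rho_k>0$.

Let $r=d(\cdot,y_k)$. Fix $L$ large and $r_0$ small. For large $k$, over the part of $\p E_k$ where $L\rho_k\le r\le r_0$, the hypersurface $\p E_k'$ is the normal graph of a function $w_k>0$. By Step 2, $w_k$ solves a linear equation $\mathcal L_kw_k=0$, where at each scale $\mathcal L_k$ is as close as we wish to the Jacobi operator $\mathcal L_\bC$ of a Euclidean Simons cone. Since $\mathcal L_\bC r^{-5/2}=-\frac14r^{-9/2}$, we may assume that $\mathcal L_kr^{-5/2}<0$. Put
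\[
\mu_k(s)=\max_{r=s}r^{5/2}w_k .
\]
The maximum principle gives $\mu_k(s)\le\max\{\mu_k(L\rho_k),\mu_k(r_0)\}$ for $L\rho_k\le s\le r_0$.

We claim that there are constants $L'>L$ and $C$ such that, for large $k$,
\begin{equation}\label{eq:core}
\mu_k(L'\rho_k)>\mu_k(L\rho_k),\qquad |(E_k'\setminus E_k)\cap B_{2L\rho_k}(y_k)|\le C\rho_k^{9/2}\mu_k(L\rho_k).
\end{equation}
If $t\ne t'$, then $w_k/\rho_k$ converges to the height of $S_{t'}$ over $S_t$. This is positive and asymptotic to $|t-t'|r^{-2}$, so both assertions follow. If $t=t'\ne0$, the convergence to $S_t$ is smooth on compact sets, and $w_k$ extends over the central region. After normalization it subconverges to a positive Jacobi field $v$ on $S_t$. The function $v/|\ip x\nu|$ obeys the maximum principle, so its maxima on large spheres are bounded below. By (P4), both assertions follow again.

By \eqref{eq:core}, $\mu_k(s)\le\mu_k(r_0)$ on $[L\rho_k,r_0]$. By the Harnack inequality, $\mu_k(r_0)\le Cm_k$. Hence
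\[
w_k\le Cm_kr^{-5/2},\qquad |(E_k'\setminus E_k)\cap B_s(y_k)|\le Cm_ks^{9/2}\quad(2L\rho_k\le s\le r_0/2).
\]
As in Proposition~\ref{prop:generic}, the differences divided by $m_k$ subconverge to a Jacobi field $w\ge0$ on $\bC\setminus\{o\}\subset\HH$, which is bounded at infinity. The first estimate gives $w=O(r^{-5/2})$ at $o$. The second, together with (a), gives $w\not\equiv0$.

On radial functions the hyperbolic Jacobi operator of $\bC$ is
\[
\mathcal L=\p_r^2+6\coth r\,\p_r+6\sinh^{-2}r-7.
\]
For $\psi=\cosh^4r/\sinh^3r$ one computes $\mathcal L\psi=-12\psi/\cosh^2r<0$. But $w/\psi$ tends to $0$ at $o$ and at infinity, so it has a positive interior maximum. This is a contradiction.
\end{proof}

\begin{Lemma}\label{lem:degree}
There are nonempty compact sets $K^\pm\subset\Sp\cap\{\pm\ip ab>0\}$ with the following property. If $K^\pm\subset U^\pm$, $E\in\cM(U^+,U^-)$ and $\sigma E=\HH\setminus\overline E$, then $\p E$ is singular.
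\end{Lemma}

\begin{proof}
Otherwise there are $D_k\to D_\bC$ and $E_k\in\cM(D_k)$ with this symmetry and with smooth boundary. The fixed set $\{a=0\}$ of $\sigma$ lies in $\p E_k$. Along it, the Euclidean unit normal satisfies $\sigma\nu_k=-\nu_k$. So $\nu_k$ maps the disc $\{a=0,\ |b|\le1/2\}$ to the unit sphere of $\R^4\times\{0\}$. Since $E_k\to W$, its boundary values converge to $-b/|b|$. This map has nonzero degree, a contradiction.
\end{proof}

\section{Constructing the manifolds}\label{sec:construct}

\subsection{A symmetric family of caps}

\begin{Proposition}\label{prop:caps}
There is a transverse family $\cB=\{\Delta_{-N},\dots,\Delta_N\}$ of rational caps with the following properties, where $\cB^\pm=\{\Delta_i:\pm i\ge0\}$:
\begin{enumerate}
\item $\Delta_{-i}=\Sp\setminus\sigma\overline{\Delta}_i$ for all $i$, and $\overline\Delta_i\cap\sigma\overline\Delta_j=\emptyset$ for $i,j\ge1$;
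\item all sheets of $\cB$, and all sheets of subfamilies of $\cB^+$ or of $\cB^-$, are tight;
\item the majority sheet $D(\cB,N+1)=(U^+,U^-)$ satisfies $K^\pm\subset U^\pm$.
\end{enumerate}
\end{Proposition}

The symmetric cap $\Delta_0=\{a_1>0\}$ serves to break ties. At one point of $\Sp$ it is tangent to $\{\ip ab>0\}$ with the opposite orientation. Step 1 below removes this tangency by inserting a second, very small, Simons cone. Step 2 then makes the two boundaries tangent, with the same orientation, wherever they meet.

\begin{proof}
For a function $f$ on $\Sp$ write $D_f=(\{f>0\},\{f<0\})$. Use stereographic coordinates $z=(s,x,y)\in\R\times\R^3\times\R^3$, with
\[
a=\frac{(2s,2x)}{1+|z|^2},\qquad b=\frac{(|z|^2-1,2y)}{1+|z|^2}.
\]
Then $\sigma z=(-s,-x,y)$, and $D_\bC$ is defined by $s(|z|^2-1)+2\ip xy$. Put $f_0=a_1$.

\smallskip
\textbf{Step 1.} For small $\rho>0$ let
\[
p_\rho=s(|z|^2-1)(|z|^2-\rho^2)+2\ip xy(|z|^2+\rho),\qquad f_1=p_\rho/(1+|z|^2)^3 .
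\]
The function $f_1$ is smooth on $\Sp$ and odd under $\sigma$. As $\rho\to0$ we have the locally smooth limits
\begin{alignat*}{2}
p_\rho(z)&\to|z|^2\big(s(|z|^2-1)+2\ip xy\big)&\quad&\text{on }\Sp\setminus\{0\},\\
\lambda^{-3}p_\rho(\lambda z)&\to-s|z|^2&&\text{on }\R^7\setminus\{0\},\text{ if }\lambda\to0,\ \rho/\lambda\to0,\\
\rho^{-3}p_\rho(\rho z)&\to-s(|z|^2-1)+2\ip xy&&\text{on }\R^7.
\end{alignat*}
In the first line we divide by $(1+|z|^2)^3$ near $\infty$. In each case $0$ is a regular value of the limit on the stated domain.

Let $\rho_k\to0$, and let $g_k$ be isometries. Consider the Euclidean norm of $g_k^{-1}o$ in the upper half-space. Along a subsequence it is bounded below, or is $O(\rho_k)$, or lies between these scales. After the corresponding dilation, $g_k^{-1}o$ converges to an interior point or to a point of the stated domain. So $g_kD_{f_1}$ subconverges to an isometric image of $D_\bC$, to the datum of a single cap, or to a trivial datum. All of these are tight. By Lemma~\ref{lem:criterion}, we can fix $\rho$ so that $D_{f_1}$ is tight, $0$ is a regular value of $f_1$, and $\pm f_1>0$ on $K^\pm$.

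Let $I=\{f_0=f_1=0\}$. At finite points of $I$ we have $s=\ip xy=0$, so
\[
\nabla p_\rho=(|z|^2-1)(|z|^2-\rho^2)(1,0,0)+2(|z|^2+\rho)(0,y,x).
\]
Thus $df_1$ and $df_0$ are proportional on $I$ only at $0$ and at $\infty$. At both points the factor is positive. Consequently
\begin{equation}\label{eq:convex}
(1-\tau)\,df_1+\tau\,df_0\neq0\quad\text{on }I\text{ for all }\tau\in[0,1].
\end{equation}

\smallskip
\textbf{Step 2.} Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For small $\e>0$ put
\[
\varrho=(f_0^2+f_1^2)^{1/2},\qquad\chi=\chi_0(\e\log\varrho),\qquad f_2=(1-\chi)f_1+\chi f_0 .
\]
The function $f_2$ is smooth and odd, and the support of $\chi$ shrinks to $I$ as $\e\to0$. Since $\varrho|d\chi|\le C\e$,
\[
df_2=(1-\chi)\,df_1+\chi\,df_0+O(\e).
\]
By \eqref{eq:convex}, $0$ is a regular value of $f_2$ for small $\e$.

Let $\e_k\to0$, and zoom in at $\zeta\in I$. Along a subsequence, the functions $w\mapsto\varrho(z_k+h_kw)/\max\{h_k,\varrho(z_k)\}$ converge to a limit which is positive almost everywhere. So $\chi(z_k+h_kw)$ subconverges almost everywhere to a constant $\tau$. Hence $h_k^{-1}(f_2(z_k+h_kw)-f_2(z_k))$ converges locally uniformly to the nonzero linear function in \eqref{eq:convex}. The limit datum is that of a single cap, or is trivial. The same is clear when $\zeta\notin I$, and without zooming the limit is $D_{f_1}$. So we can fix $\e$ such that $D_{f_2}$ is tight and $\pm f_2>0$ on $K^\pm$.

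If $f_2=f_0=0$ at a point, then $\chi=1$ there, and so $d\chi=0$. Therefore
\begin{equation}\label{eq:tangent}
df_2=df_0\quad\text{on }\{f_2=f_0=0\}.
\end{equation}

\smallskip
\textbf{Step 3.} Let $U=\{f_2>0\}$, and let $d$ be the signed distance to $\p U$, positive in $U$. There is $r>0$ such that, for every $k$, the set $\{d\ge1/k\}$ can be covered by finitely many caps $\Delta_1,\dots,\Delta_N$ of radius greater than $r$ with closures in $U$. Define $\Delta_{-i}$ by (1). We claim that, for large $k$ and \emph{any} such cover, the majority sheet $D_k$ is tight.

By construction $U_k^\pm\supset\{\pm d\ge1/k\}$. So $D_k\to D_{f_2}$, and zooming in away from $\p U$ gives trivial limits. At points of the layer $\{|d|\le1/k\}$, the inner normals of all the spheres $\p\Delta_i$ are within $o(1)$ of $\nabla d$. For $i>0$ this holds because $\Delta_i\subset U$ has radius greater than $r$. For $i<0$ it follows by symmetry, and for $i=0$ it follows from \eqref{eq:tangent}.

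Take a chart at $\zeta\in\p U$ and a cone of directions about $\nabla d(\zeta)$ of any half-angle less than $\pi/2$. Near $\zeta$ and for large $k$, a segment with direction in this cone increases $d$, and it cannot leave any $\Delta_i$ or $\overline\Delta_i$ while it is in the layer. So, near $\zeta$, $U_k^+$ is stable under adding vectors of the cone, and $U_k^-$ is stable under subtracting them. As $U_k^+\cup U_k^-$ is dense, zooming in at $\zeta$ produces the datum of a single cap or a trivial datum. Lemma~\ref{lem:criterion} proves the claim.

Fix such a $k$, so large that (3) holds. The conditions on $\Delta_1,\dots,\Delta_N$ are open. Perturb $\cB^+$ into the open dense set of Proposition~\ref{prop:generic}, and return $\Delta_0$ to its place by an isometry close to the identity. Then perturb $\Delta_1,\dots,\Delta_N$ to be rational. Now all sheets of subfamilies of $\cB^+$ are tight, and by symmetry so are those of $\cB^-$. Spheres with positive and negative indices are disjoint, so $\cB$ is transverse. Finally, $D(\cB,N+j)=D(\cB^+,j)$ for $j\ge2$, and the sheets below the majority sheet are obtained from these by symmetry.
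\end{proof}

\subsection{Closing up}

\begin{Theorem}\label{thm:close}
There are a convex cocompact subgroup $\Lambda\le\Gamma$ normalized by $\sigma$, and a $\Lambda$-invariant locally polyhedral open set $V\subset\HH$, such that:
\begin{enumerate}
\item $\sigma V=\HH\setminus\overline V$, and $\p V/\Lambda$ is compact;
\item the datum $D_V$ is tight and satisfies $K^\pm\subset U^\pm$.
\end{enumerate}
Here $D_V=(U^+,U^-)$, where $U^+$ \emph{(}respectively $U^-$\emph{)} is the set of points of $\Sp$ at which $\HH\setminus V$ \emph{(}respectively $V$\emph{)} does not accumulate.
\end{Theorem}

\begin{proof}
Let $v_i\in\cO_K^9$ define $\Delta_i$, with $v_{-i}=-\sigma v_i$, and let $H_i$ be its hyperplane. Call a family \emph{admissible} if it is an isometric image of $\cB$ or of a subfamily of $\cB^\pm$. Passing to the complementary caps preserves admissibility, by Proposition~\ref{prop:caps}(1). For an admissible family, consider the union of its hyperplanes, and the boundary of the set of points lying in at least $j$ of its half-spaces. Up to isometry there are finitely many such sets, so all of them are $c$-quasiconvex for one $c$. Let $R$ be large. Constants below do not depend on $R$.

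\smallskip
\textbf{Step 1. A congruence subgroup.} We use a well known argument, as in \cite{Millson}. Suppose that the hyperplanes of $v\in G(m)v_i$ and $v'\in G(m)v_j$ are at distance at most $10R$. Then $q(v,v')-q(v_i,v_j)$ lies in $m\cO_K$, and all its Galois conjugates are bounded independently of $m$. So we can fix $m$ such that
\begin{equation}\label{eq:gram}
q(v,v')=q(v_i,v_j)
\end{equation}
for all such pairs. If $i=j$, then $q(v-v')=0$, and so $v=v'$.

Thus the vectors of $\bigcup_iG(m)v_i$ whose hyperplanes meet a given ball of radius $5R$ have distinct indices, and they have the same Gram matrix as the corresponding $v_i$. Since $q$ is anisotropic, both spans are nondegenerate. By Witt's theorem, these vectors define an isometric image of the corresponding subfamily of $\cB$, or of its complementary family.

\smallskip
\textbf{Step 2. Separating positive from negative indices.} A proper subfamily which has indices of both signs need not be admissible, so we must prevent it from appearing. Let $Z^+$ be the piece of $\bigcup_{i\ge1}G(m)H_i$ containing $H_1,\dots,H_N$, in the sense of Lemma~\ref{lem:qc}. Let $\cZ^+\subset\bigcup_{i\ge1}G(m)v_i$ be the set of vectors whose hyperplanes lie in $Z^+$, and let $Q^+$ be the stabilizer of $Z^+$ in $G(m)$. The pieces form a locally finite invariant family, so $Q^+$ acts cocompactly on $Z^+$. Hence $Q^+$ is quasiconvex. Put
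\[
Z^-=\sigma Z^+,\qquad\cZ^-=-\sigma\cZ^+,\qquad Q^-=\sigma Q^+\sigma .
\]
The set $\{\gamma\in G(m):d(\gamma Z^+,Z^-)\le2R\}$ is a finite union of double cosets $Q^-\gamma Q^+$. By (G1) and (G2), there is a finite index subgroup $\Gamma'\le G(m)\cap\Gamma$ which misses all of them except $Q^-Q^+$. We may assume that $\sigma$ normalizes $\Gamma'$. Define
\[
\cA=G(m)v_0\cup\Gamma'\cZ^+\cup\Gamma'\cZ^- .
\]
This set is invariant under $\Gamma'$ and under $-\sigma$.

\smallskip\noindent
\textbf{Claim.} \emph{In every ball $B_R(x)$, the cooriented hyperplanes of $\cA$ are exactly those of an admissible family.}
\smallskip

By Step 1, we need only consider a ball which meets both $\gamma_1Z^+$ and $\gamma_2Z^-$, with $\gamma_1,\gamma_2\in\Gamma'$. Then $\gamma_2^{-1}\gamma_1\in Q^-Q^+$, so there is $\gamma\in G(m)$ with $\gamma_1\cZ^+=\gamma\cZ^+$ and $\gamma_2\cZ^-=\gamma\cZ^-$. In particular $\gamma v_i\in\cA$ for all $i$.

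By quasiconvexity and thinness of triangles, the segment from $\gamma o$ to $x$, apart from a final portion of length $R+C$, lies within a distance $C$ of both $\gamma Z^+$ and $\gamma Z^-$. In $B_R(o)$ we have $Z^\pm=\bigcup_{\pm i\ge1}H_i$. These two finite unions are disjoint at infinity, so their $C$-neighbourhoods have bounded intersection. Hence $d(x,\gamma o)\le R+C'\le2R$. By Step 1, any vector of $\cA$ with index $i$ whose hyperplane meets $B_R(x)$ equals $\gamma v_i$. So the family $\gamma\cB$ proves the claim.

\smallskip
\textbf{Step 3. The set $V$.} Let $u$ be the integer valued function which jumps by $1$ on entering each half-space of $\cA$, and which near $o$ counts the half-spaces of $\cB$. Then $u\circ\sigma=2N+1-u$ almost everywhere, and $u\circ\gamma-u$ is constant for $\gamma\in\Gamma'$. By the claim, Lemma~\ref{lem:qc} applies to each $\p\{u\ge j\}$. By symmetry, $o\in\p\{u\ge N+1\}$. Let $Z$ be the piece of this boundary which contains $o$.

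With its orientation, $Z$ is a cycle, so it is the boundary of an integer valued function. Normalize this function to agree with the indicator of $\{u\ge N+1\}$ on the $(c+1)$-neighbourhood of $Z$, which is connected. Every component of $\HH\setminus Z$ meets that neighbourhood. So the function is the indicator of a set $V$ with $\p V=Z$. Put
\[
\Lambda=\{\gamma\in\Gamma':u\circ\gamma=u,\ \gamma Z=Z\}.
\]
The pieces of all the $\p\{u\ge j\}$, labelled by $j$, form a locally finite family permuted by $\Gamma'$. So $\Lambda$ acts cocompactly on the $c'$-quasiconvex set $Z$, and is convex cocompact. It is normalized by $\sigma$, and (1) holds.

\smallskip
\textbf{Step 4. Tightness.} Carry out the construction for $R_k\to\infty$, obtaining $V_k$ and $Z_k$, and let $g_k$ be isometries. If $d(o,g_kZ_k)\to\infty$, then the visual diameter of $g_kZ_k$ tends to $0$ by quasiconvexity. So $g_kD_{V_k}$ subconverges to a trivial datum.

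Suppose instead that $d(o,g_kZ_k)$ is bounded. In $B_{R_k/2}(o)$, the set $g_kV_k$ consists of the points lying in at least $j_k$ half-spaces of an admissible family. Pass to a subsequence along which these half-spaces converge. By Remark~\ref{rem:zoom}, $g_kV_k$ converges to the set $V_\infty$ of points lying in at least $j$ half-spaces of a family $\cB_\infty$, which is admissible or is a corner. In either case $D_\infty=D(\cB_\infty,j)$ is tight.

It remains to see that $g_kD_{V_k}\to D_\infty$. By quasiconvexity, the segment or ray from $o$ to any point in the closure of $g_kZ_k$ in $\HH\cup\Sp$ stays within a fixed distance $C$ of $g_kZ_k$. Let $K'\subset U_\infty^+$ be compact, and let $T$ be large. On each ray from $o$ to $K'$, the ball of radius $C+2$ about the point at distance $T$ lies in $V_\infty$. For large $k$, the concentric ball of radius $C+1$ lies in $g_kV_k$. So the rest of the ray, including its endpoint, misses the closure of $g_kZ_k$. Thus $K'$ lies in the positive set of $g_kD_{V_k}$. The same argument applies to $U_\infty^-$.

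By Lemma~\ref{lem:criterion}, $D_{V_k}$ is tight for large $k$. Taking $g_k$ to be the identity gives $D_{V_k}\to D(\cB,N+1)$, and so $K^\pm\subset U^\pm$ for large $k$.
\end{proof}

\section{Proof of the main Theorem~\ref{thm:main}}\label{sec:main}

Let $X=\HH/\Lambda$. Let $\delta$ be the distance to its compact convex core, and put $X_r=\{\delta\le r\}$. All cycles and homologies in $X$ have compact support.

\subsection{A singular minimizer in $X$}

\begin{Proposition}\label{prop:X}
The homology class of $\p V/\Lambda$ in $X$ has a unique mass minimizer $T$. It has multiplicity one, lies in the core, and is singular. All its singular points are Simons points.
\end{Proposition}

\begin{proof}
The nearest point retraction onto the core is $1$-Lipschitz, and strictly decreases any mass outside the core. So minimizers exist, and all of them lie in the core. Each is the boundary of an integer valued function which equals the indicator of $V/\Lambda$ outside a compact set. By truncation, this function is the indicator of a set $E$. By the coarea formula, $1_E$ also minimizes total variation under real valued perturbations with compact support.

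We check that the lift $\tilde E\subset\HH$ is a minimizer. Let $F$ differ from $\tilde E$ in a compact subset of a ball $B$, and let $l$ bound the multiplicity of the projection $\pi:B\to X$. The derivative of $1_E+l^{-1}\pi_*(1_F-1_{\tilde E})$ is
\[
(1-l^{-1}\pi_*1_B)\,D1_E+l^{-1}\pi_*(D1_F|_B).
\]
Its mass is at most $\Per(E)+l^{-1}(\Per(F;B)-\Per(\tilde E;B))$. Hence $\Per(F;B)\ge\Per(\tilde E;B)$.

The limit set of $\Lambda$ is $\Sp\setminus(U^+\cup U^-)$, and $\p\tilde E$ lies in its convex hull. So $\tilde E\in\cM(D_V)$. If $E$ and $E'$ both minimize in $X$, then so do $E\cap E'$ and $E\cup E'$. Their lifts are nested, so they coincide by tightness. This proves uniqueness.

The complement of $\sigma E$ is also a minimizer, so it equals $E$. By Lemma~\ref{lem:degree}, $T=\p E$ is singular. The last assertion follows from tightness.
\end{proof}

\subsection{Passing to a closed manifold}
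By separability the core embeds in a closed cover. However, $T$ might be homologous there to a smaller cycle far away. We now rule this out.

\begin{Proposition}\label{prop:transfer}
There is a finite cover $M$ of $\HH/\Gamma$ in which $X_1$ embeds and $T$ is the unique mass minimizer in its homology class.
\end{Proposition}

\begin{proof}
Let $A$ be the mass of $T$. Choose a loxodromic element of $\Gamma$ whose fixed points lie in a small cap in $U^+$ that is disjoint from its other $\Lambda$-translates. For a high power $\gamma$ of this element, Klein's combination theorem shows that $\langle\Lambda,\gamma\rangle=\Lambda*\langle\gamma\rangle$ is convex cocompact. By (G1), there are a finite index subgroup $\Gamma_1\le\Gamma$ containing $\Lambda$ and an epimorphism $\beta:\Gamma_1\to\Z$ with $\beta(\Lambda)=0$. Let $M_1=\HH/\Gamma_1$, and let $\tilde M_1=\HH/\ker\beta$ be its infinite cyclic cover. We record three facts.

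\begin{enumerate}[label=(\roman*),leftmargin=*]
\item There is $n_0$ such that, in any cover of $M_1$, the support of a minimizing cycle of mass at most $A$ is covered by $n_0$ unit balls. This follows from monotonicity.

\item There is $C_0$ such that every compactly supported $\Phi\ge0$ on $\tilde M_1$ with total variation at most $2A$ has integral at most $C_0(1+r)$ over any set of diameter at most $\operatorname{diam}X_r$. To see this, cover $\tilde M_1$ by the translates of a bounded connected smooth domain, with consecutive translates overlapping. By the Poincar\'e inequality, the averages of $\Phi$ over consecutive translates differ by at most a constant times the variation there. The averages vanish far away, so they are all at most $CA$.

\item There is $r_1\ge2$ such that, for $r\ge r_1$, each component of the shell $\{r-1<\delta<r\}$ in $X$ has volume greater than $C_0(1+r)$. Indeed, $\{\delta=1\}$ has finitely many components, and the nearest point map from $\{\delta=r\}$ onto $\{\delta=1\}$ has Lipschitz constant at most $\cosh1/\cosh r$.
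\end{enumerate}

Put $r_2=r_1+3n_0$. Since $\Lambda$ is separable, there is a finite index subgroup $\Gamma_2\le\Gamma_1$ containing $\Lambda$ such that $X_{r_2+3}$ embeds in $M_2=\HH/\Gamma_2$. Let $\tilde M_2=\HH/(\Gamma_2\cap\ker\beta)$, with deck group $\Z$ over $M_2$, and let $M=\tilde M_2/p\Z$ for a large integer $p$. Then $X_{r_2+3}$ embeds in $M$.

Let $T'$ be a minimizer homologous to $T$ in $M$. Write $T'-T=\p\varphi$, where $\varphi$ is an integer valued function. Choose a smooth $\Z$-equivariant map $h:\tilde M_2\to\R$, and a compact connected neighbourhood of $\{h=0\}$. If $p$ is large, (i) shows that some translate of this neighbourhood has image in $M$ disjoint from $X_{r_2+3}$ and from $T'$. The function $\varphi$ is constant on this image, and we normalize it to vanish there.

Cutting $M$ along the corresponding level of $h$, we may regard $\varphi$ as a compactly supported function on $\tilde M_2$ with total variation at most $2A$. Apply (ii) to the pushforward of $|\varphi|$ to $\tilde M_1$. This gives
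\begin{equation}\label{eq:linear}
\int_{X_r}|\varphi|\le C_0(1+r)\qquad\text{for }r\le r_2 .
\end{equation}
A unit ball meets at most three of the shells with $r=r_1,r_1+1,\dots,r_2$. So one of these shells is disjoint from $T'$. On each of its components $\varphi$ is a constant integer. By (iii) and \eqref{eq:linear}, this integer is $0$.

Therefore the part of $T'$ enclosed by the shell is homologous to $T$ in $X$. By Proposition~\ref{prop:X} it has mass at least $A$, with equality only if it is $T$. Hence $T'=T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifold $M$ is a finite oriented cover of $M_0$. Let $\Sigma$ be a component of $T$ which contains a singular point. If $\Sigma'$ is homologous to $\Sigma$ and has no greater mass, then $T-\Sigma+\Sigma'$ is a minimizer in the class of $T$. So $\Sigma'=\Sigma$. The other assertions follow from Proposition~\ref{prop:X}.
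\end{proof}

\section{Proof of Theorems~\ref{thm:iso} and \ref{thm:product}}\label{sec:iso}

The next lemma adapts to covering spaces the stretching arguments of \cite{CES,Niu,MN1}.

\begin{Lemma}\label{lem:cyclic}
Let $M$ be a closed connected oriented Riemannian manifold. Let $\Sigma$ be a nonempty hypersurface of multiplicity one, with connected regular part, which is the unique minimizer in its homology class. Let $M_p$ be the $2p$-fold cyclic cover dual to $\Sigma$, and call the lifts of $M\setminus\Sigma$ \emph{blocks}. For large $p$, the half volume isoperimetric regions of $M_p$ are exactly the unions of $p$ consecutive blocks.
\end{Lemma}

\begin{proof}
Since $\Sigma$ does not bound, $M\setminus\Sigma$ is connected. So $M_p$ is a cyclic chain of $2p$ connected blocks. Let $A$ be the area of $\Sigma$, and let $\Omega$ be isoperimetric of half volume. Then $\Per(\Omega)\le2A$. Constants below do not depend on $p$.

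Fix a radius smaller than the injectivity radius of $M$. By averaging and continuity, there is a ball of this radius in which both $\Omega$ and its complement have volume at least $c>0$. By compactness in $BV$, there is a vector field $Y$ supported in this ball with $\|Y\|_{C^1}\le C$ and $\int_\Omega\operatorname{div}Y\ge1$. The first variation formula then bounds the constant mean curvature of $\p\Omega$ by $CA$. By monotonicity, $\p\Omega$ is covered by a bounded number of unit balls.

So all but a bounded number of closed blocks miss $\p\Omega$. For large $p$, the volume constraint shows that one of them lies in $\Omega$ and another lies in its complement. Removing these two leaves two chains of blocks. The part of $\p\Omega$ in each chain is homologous, up to sign, to a lift of $\Sigma$. Projecting to $M$, we see that each part has area at least $A$, so equality holds. By uniqueness, each part projects to $\pm\Sigma$ without loss of mass. It is therefore supported in the preimage of $\Sigma$, and by the constancy theorem it is a single lift. The volume constraint finishes the proof.
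\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
The link of $\bC$ is connected, so the regular part of $\Sigma$ is connected. Apply Lemma~\ref{lem:cyclic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $T'$ be homologous to $\Sigma\times N$. Almost every slice of $T'$ by the projection to $N$ is homologous to $\Sigma$. By the coarea inequality, the mass of $T'$ is at least that of $\Sigma\times N$. If equality holds, then almost every slice equals $\Sigma$, and the coarea factor is $1$ almost everywhere on $T'$. So $T'$ is supported in $\Sigma\times N$, and equals it by the constancy theorem. Lemma~\ref{lem:cyclic} gives the isoperimetric statement.

A flat torus $N$ gives a locally symmetric product. If $\dim N\ge2$, a hyperbolic $N$ scaled to have $\mathrm{Ric}=-7g_N$ gives one which is also Einstein.
\end{proof}

\section{Open problems}

\noindent\textbf{1. Hyperbolic manifolds of higher dimension.}
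We expect Theorems~\ref{thm:main} and \ref{thm:iso} to have hyperbolic analogues in all dimensions greater than $8$, but we have not proved this. In even dimensions the symmetric cones $\{|x|=|y|\}$ are available. The main missing ingredient is the generic smoothness in Lemma~\ref{lem:monotone}, and results of this kind are known only in low dimensions \cite{CMS,CMSW}. In odd dimensions there is no quadratic cone with an isolated singularity whose sides are exchanged by an isometry, so a new local model is needed.

\medskip
\noindent\textbf{2. Congruence and non-arithmetic manifolds.}
Our covers come from separability and compactness arguments, so we have no bound on their degree. Can $M$ be chosen to be a congruence manifold? Does every closed hyperbolic $8$-manifold, arithmetic or not, have a finite cover with a singular isoperimetric region?

\end{document}
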